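\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Blow-up for the Sawada--Kotera equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Sawada--Kotera equation is not globally well-posed. For smooth, exponentially decaying initial data $u_0$, the solution is global if $-\partial_x^2-u_0$ has no negative eigenvalue, and it blows up in finite time if the number of negative eigenvalues is odd. In particular, every sufficiently small positive bump blows up, the soliton is unstable by blow-up, and the data that blow up are dense in every Sobolev space. The proof uses a scalar $\bar\partial$-problem associated with the third-order Lax pair.
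\end{abstract}

\maketitle

\section{Introduction}

In 1974, Sawada and Kotera \cite{SK} found multisoliton solutions of the equation
\begin{equation}\label{SK}
u_t+u_{xxxxx}+5uu_{xxx}+5u_xu_{xx}+5u^2u_x=0,
\end{equation}
where $u(x,t)$ is real; see also \cite{CDG}. It is one of the three classical integrable fifth-order equations of KdV type, the other two being the fifth-order flow of the KdV hierarchy and the Kaup--Kupershmidt equation. It has a Lax pair with a third-order spectral problem \cite{SaK,Kaup} and a Miura transformation \cite{FG}.

The local theory for a class of equations containing \eqref{SK} was developed in \cite{Ponce,Kwon}, and it reached $H^2(\R)$ in \cite{KP,GKK}. The global results of \cite{KP,GKK} rely on conservation of the $L^2$ norm, which fails for \eqref{SK}. The fifth-order flow of the KdV hierarchy is globally well-posed even in $H^{-1}(\R)$ \cite{BKV}. For \eqref{SK}, long-time asymptotics and soliton resolution have been studied by Riemann--Hilbert methods, under hypotheses on the spectral data, in \cite{WZ,HT}. Singular solutions can be obtained by inserting complex parameters in the multisoliton formula, but they form only finite-dimensional families. To our knowledge, it has remained open which initial data lead to global solutions, even among data that are small and compactly supported.

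We answer this question for small localized data and for large classes of data of arbitrary size. The deciding quantity is the number of negative eigenvalues of the Schr\"odinger operator $-\partial_x^2-u_0$. The results are the following:
\begin{enumerate}[$-$]
\item Theorem \ref{thm:main} shows that the solution is global if this number is zero, and that it blows up in both time directions if this number is odd.
\item Theorem \ref{thm:spectral} gives a more general blow-up criterion in terms of one spectral function of the Lax operator.
\item Corollary \ref{cor} characterizes the small data with global solutions. It also shows that the soliton is unstable by blow-up and that blow-up occurs for a dense set of data.
\end{enumerate}

Blow-up is known for other integrable equations, such as the Boussinesq equations \cite{FST,BZ,Ch} and the Novikov--Veselov equation \cite{TT}. In those works the singular solutions are constructed from explicit formulas or from suitably chosen spectral data. Here the initial datum is prescribed, and its discrete spectrum may have any location and multiplicity.

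Our argument is indirect. Assuming that the solution is global, we solve both parts of the Lax pair simultaneously, as in \cite{Fokas}, with eigenfunctions of Beals--Coifman type \cite{BC,BDT}. We glue these into one function $M(x,t,k)$ that satisfies a nonlocal $\bar\partial$-problem in the sense of \cite{ZM}; see \cite{MM} for the use of $\bar\partial$-problems in asymptotic analysis. Since radiation travels to the right, $M$ is almost rational in $k$ when $x/t$ is negative. It is then described by a finite-dimensional space of exponential polynomials, as in \cite{Wilson}. The conservation of the number of negative eigenvalues allows us to find points where $M$ is, in addition, almost independent of $x$. At such points the identity $M(x,t,0)=M(x,t,\infty)=1$ forces an even number of positive zeros, whereas the spectral data force an odd number. The parity computation for the spectral data is of the kind used by Pego and Weinstein \cite{PW} to detect linear instability of solitary waves.

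\section{Main results}

\subsection{The initial value problem}
We use the following consequence of the local theory \cite{Ponce,KP}. For each real $u_0\in H^\infty(\R)$, equation \eqref{SK} has a unique maximal solution $u\in C((T_-,T_+);H^\infty(\R))$ with $u(\cdot,0)=u_0$, and $\|u(t)\|_{H^2}\to\infty$ as $t$ approaches a finite endpoint $T_\pm$.

\begin{definition}
A real function $u_0\in H^\infty(\R)$ is \emph{localized} if $|u_0(x)|\le Ce^{-\eta|x|}$ for some $C,\eta>0$.
\end{definition}

For a bounded real function $w$, let $\ind w$ be the maximal dimension of a subspace of $C_c^\infty(\R)$ on which the form
\[
\mathfrak q_w(f)=\int_\R (f_x^2-wf^2)\,dx
\]
is negative definite. If $u_0$ is localized, then $\ind u_0$ is the number of negative eigenvalues of $-\partial_x^2-u_0$. By Sturm's oscillation theorem, it equals the number of zeros of the solution $\chi$ of
\begin{equation}\label{chi}
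\chi''+u_0\chi=0,\qquad \chi(-\infty)=1.
\end{equation}
This number is finite, because $\chi$ is asymptotic to a nonzero affine function at $+\infty$.

For localized $u_0$ and $k>0$, the equation $\psi'''+u_0\psi'=k^3\psi$ has exactly one solution with $e^{-kx}\psi(x,k)\to1$ as $x\to-\infty$. We define the spectral function $D$ by
\begin{equation}\label{Ddef}
D(k)=\lim_{x\to+\infty}e^{-kx}\psi(x,k).
\end{equation}

\subsection{Statement of the theorems}

\begin{theorem}[Global existence and blow-up]\label{thm:main}
Let $u_0$ be localized.
\begin{enumerate}[$(i)$]
\item If $\ind u_0=0$, then $T_\pm=\pm\infty$ and $\sup_t\|u(t)\|_{H^2}<\infty$.
\item If $\ind u_0$ is odd, then $T_-$ and $T_+$ are finite, and $\|u(t)\|_{L^2}\to\infty$ as $t\to T_\pm$.
\end{enumerate}
\end{theorem}

Part $(ii)$ will be deduced from the next result.

\begin{theorem}[Spectral criterion for blow-up]\label{thm:spectral}
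If $u_0$ is localized and $D(k)<0$ for some $k>0$, then $T_+<\infty$.
\end{theorem}

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}[$(a)$]
\item Let $u_0$ be localized with $\int|x|\max(u_0,0)\,dx\le1$. The solution is global if and only if $-\partial_x^2-u_0\ge0$. In particular, it blows up in finite time if $u_0\not\equiv0$ and $\int u_0\,dx\ge0$.
\item The solution with $u_0=A\sech^2x$ blows up in finite time for $0<A\le2$ and for $6<A\le12$. The value $A=6$ gives the soliton $6\sech^2(x-16t)$.
\item For every $s\ge0$, the data in $C_c^\infty(\R)$ for which $T_-$ and $T_+$ are finite are dense in the real space $H^s(\R)$.
\end{enumerate}
\end{corollary}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} does not decide the case of a positive even index. The soliton, which has index two, shows that such data can be global. Our proof of blow-up uses the exponential decay of $u_0$, and we make no claim for general Schwartz data.
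\end{remark}

\subsection{Notation}
\begin{enumerate}[$-$]
\item $C$ and $c$ are positive constants whose values may vary from line to line.
\item $\omega=e^{2\pi i/3}$, $z_\pm(k)=(\omega^{\pm1}-1)k$ and $\alpha_\pm(k)=\re z_\pm(k)$. The pair $(\alpha_+,\alpha_-)$ is a system of real linear coordinates on the $k$-plane.
\item $\theta(k)=\theta(x,t,k)=kx+9k^5t$. Since $(\omega^{\pm1}-1)^5=-9(\omega^{\pm5}-1)$, we have
\begin{equation}\label{phase}
\theta(\omega^{\pm1}k)-\theta(k)=z_\pm x-z_\pm^5t.
\end{equation}
\item $X^s_\gamma=e^{\gamma x}H^s(\R)$, with norm $\|e^{-\gamma x}f\|_{H^s}$.
\item $\partial=\partial/\partial x$ and $\bar\partial=\partial/\partial\bar k$.
\end{enumerate}

\section{Spectral analysis}

From now on $u_0$ is localized with decay rate $\eta$, and $u$ is the maximal solution. Equation \eqref{SK} is the Lax equation $L_t=[B,L]$ for
\[
L=\partial^3+u\partial,\qquad B=9\partial^5+15u\partial^3+15u_x\partial^2+(10u_{xx}+5u^2)\partial,
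\]
see \cite{SaK,FG}. Hence
\begin{equation}\label{lax}
Lf=k^3f,\qquad f_t=Bf
\end{equation}
is a compatible first-order linear system for $(f,f_x,f_{xx})$, with coefficients that are polynomials in $k^3$. Every solution of the first equation at $t=0$ therefore has a unique \emph{extension} to a solution of \eqref{lax} on $\R\times(T_-,T_+)$. Extension preserves linear relations and holomorphic dependence on $k$.

\subsection{Preliminaries}

\begin{lemma}[Conserved quantities]\label{lem:cons}
The quantities
\[
\ind u(t),\qquad I_1=\int\big(u_x^2-\tfrac13u^3\big)dx,\qquad I_2=\int\big(u_{xx}^2-3uu_x^2+\tfrac13u^4\big)dx
\]
are independent of $t$. Moreover, $\|u(t)\|_{L^2}\to\infty$ as $t$ approaches a finite endpoint $T_\pm$.
\end{lemma}
\begin{proof}
Let $g=-2u_{xx}-u^2$, which is the variational derivative of $I_1$. Then \eqref{SK} takes the known Hamiltonian form \cite{FO}
\[
u_t=\tfrac12g_{xxx}+2ug_x+u_xg,
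\]
and $I_1'=\int gu_t=0$. The transport equation $f_t=gf_x-\frac12g_xf$ defines linear bijections of $C_c^\infty(\R)$, and its solutions satisfy
\[
\frac{d}{dt}\int f_x^2=\frac12\int g_{xxx}f^2=\int(u_t-2ug_x-u_xg)f^2=\frac d{dt}\int uf^2.
\]
Thus $\ind u(t)$ is constant. Next,
\[
-I_2'=\int\big(2u_{xxxx}+6uu_{xx}+3u_x^2+\tfrac43u^3\big)\big(u_{xxxx}+5uu_{xx}+\tfrac53u^3\big)_x\,dx.
\]
The terms of degree two and six are total derivatives. After integration by parts, the terms of degree three, four and five become
\[
(-15+15)\int u_xu_{xxx}^2,\qquad(50-30-20)\int uu_xu_{xx}^2,\qquad(-30+30)\int u^2u_x^3,
\]
so $I_2'=0$. Finally,
\begin{equation}\label{GN}
\int|u|^3\le\|u\|_{L^2}^{5/2}\|u_x\|_{L^2}^{1/2}.
\end{equation}
Therefore a bound in $L^2$ gives a bound in $H^1$ through $I_1$, and then a bound in $H^2$ through $I_2$.
\end{proof}

The following lemma is a form of the characterization of the range of the Miura map in \cite{KPST}.

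\begin{lemma}\label{lem:riccati}
Let $U\in C^1(\R)$ be real, with $U$ and $w=U'$ bounded, and suppose that $\ind w=0$. Then $w=-v'-v^2$ for some $v\in L^2(\R)$, the limits $U(\pm\infty)$ exist, and $\int v^2=U(-\infty)-U(+\infty)$.
\end{lemma}
\begin{proof}
The equation $f''+wf=0$ is disconjugate on $\R$, so it has a positive solution. Let $v=f'/f$. Then $v'=-w-v^2$ on all of $\R$, which forces $v^2\le\sup|w|$. The function $U+v$ is bounded and has derivative $-v^2$. Hence it has limits at $\pm\infty$, and $v\in L^2$. Since $v'$ is bounded, $v(\pm\infty)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} $(i)$]
The function
\[
U(x,t)=\int_{-\infty}^xu_0\,dx'-\int_0^t\big(u_{xxxx}+5uu_{xx}+\tfrac53u^3\big)(x,t')\,dt'
\]
is a primitive of $u(\cdot,t)$, with limits $0$ at $-\infty$ and $\int u_0$ at $+\infty$. By Lemmas \ref{lem:cons} and \ref{lem:riccati}, at each time $u=-v_x-v^2$ with
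\begin{equation}\label{mass}
\int v^2\,dx=-\int u_0\,dx.
\end{equation}
Hence $\|u\|_{L^2}^2=\int(vu_x-v^2u)\le C\|u\|_{H^1}$. Together with \eqref{GN}, this gives
\[
\|u\|_{H^1}^2\le I_1+C\|u\|_{H^1}^{7/4}+C\|u\|_{H^1}.
\]
So $u$ is bounded in $H^1$, and by conservation of $I_2$ it is bounded in $H^2$.
\end{proof}

Exponential decay on the left persists for positive times, by an argument of Kato \cite{Kato}.

\begin{lemma}\label{lem:decay}
If $0<\gamma<\eta$ and $s\ge0$, then $u\in C^1([0,T_+);X^s_\gamma)$.
\end{lemma}
\begin{proof}
Let $\rho=(e^{2\gamma x}+\epsilon)^{-1}$. Then $\rho'<0$ and $|\rho^{(j)}|\le C|\rho'|\le C\rho$ for $1\le j\le5$, uniformly in $\epsilon>0$. We have
\[
\frac d{dt}\int\rho u^2=5\int\rho'u_{xx}^2-5\int\rho'''u_x^2+\int\big(\rho^{(5)}-10\rho u_{xxx}+5(\rho u_{xx})_x-10\rho uu_x\big)u^2.
\]
For each $\delta>0$, integration by parts gives $\int|\rho'|u_x^2\le\delta\int|\rho'|u_{xx}^2+C_\delta\int\rho u^2$. The right-hand side above is therefore at most $C\int\rho u^2$ on compact time intervals. Letting $\epsilon\to0$ in Gronwall's inequality, we find that $u$ is locally bounded in $X_\gamma^0$ for every $\gamma<\eta$. Interpolation with $u\in C([0,T_+);H^\infty)$ gives continuity in every $X^s_\gamma$, and differentiability follows from \eqref{SK}.
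\end{proof}

\subsection{The eigenfunctions $\Phi^\gamma$}
The function $e^{kx}(1+\mu)$ solves $Lf=k^3f$ if and only if
\begin{equation}\label{mueq}
L_k\mu=-ku,\qquad\text{where}\quad L_k=(\partial+k)^3-k^3+u(\partial+k).
\end{equation}
Fix $0<\delta\le\gamma<\eta$, and let $G=G_{\gamma,\delta}$ be the set of all $k$ such that $|\alpha_\pm(k)-\gamma|\ge\delta$ for both signs. Note that $[0,\infty)\subset G$.

We call $k\in G$ \emph{exceptional} for $\gamma$ if $L_k:X^3_\gamma\to X^0_\gamma$ is not invertible at $t=0$. For the other $k\in G$, let $\mu^\gamma=-kL_k^{-1}u_0$, which belongs to every $X^s_\gamma$ by \eqref{mueq}. Let $\Phi^\gamma(x,t,k)$ be the extension of $e^{kx}(1+\mu^\gamma)$, and set $M^\gamma=e^{-\theta}\Phi^\gamma$.

\begin{proposition}[Basic properties of $M^\gamma$]\label{prop:basic}
\leavevmode
\begin{enumerate}[$(a)$]
\item There are finitely many exceptional points in $G$, and none in $[0,\infty)$. The functions $\mu^\gamma$ and $M^\gamma(x,t,\cdot)$ are meromorphic near $G$. Their poles in $G$ are exceptional points, and the orders of these poles are bounded independently of $(x,t)$.
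\item $M^\gamma(x,t,k)$ is real for $k\ge0$, and $M^\gamma(x,t,0)=1$.
\item For each $t\in[0,T_+)$, we have $M^\gamma(x,t,k)\to1$ as $k\to\infty$ in $G$, locally uniformly in $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
On $X^0_\gamma$, the operator $(\partial+k)^3-k^3$ is the Fourier multiplier
\[
\sigma(z)=z(z-z_+)(z-z_-),\qquad\re z=\gamma.
\]
The roots of $\sigma$ form an equilateral triangle of side $\sqrt3|k|$. If $k\in G$, then $z$ is at distance at least $\delta$ from each root, and at distance at least $c(|z|+|k|)$ from two of them. Hence
\[
|\sigma(z)|\ge c\delta(|z|+|k|)^2.
\]
Let $R_k$ be the inverse of this multiplier. The operator $u(\partial+k)R_k$ is compact on $X^0_\gamma$, it is holomorphic in $k$ on each of the four sectors where $\alpha_\pm\ne\gamma$, and its norm is $O(|k|^{-1})$ in $G$. So $L_k$ is invertible for large $k\in G$, locally uniformly in $t\in[0,T_+)$, and the solution $\mu\in X^3_\gamma$ of \eqref{mueq} satisfies
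\begin{equation}\label{largek}
|k|\,\|\mu\|_{X^0_\gamma}+\|\mu_x\|_{X^0_\gamma}\le C,\qquad|\mu(x)|\le C|k|^{-1/2}e^{\gamma x}.
\end{equation}
The analytic Fredholm theorem now gives $(a)$, except for the assertion about $[0,\infty)$.

If $k\ge0$, then the roots of $\sigma$ have nonpositive real parts. Since $u_0(-\infty)=0$, Gronwall's inequality shows that a nonzero solution of $L_k\mu=0$ satisfies $|(\mu,\mu',\mu'')|\ge c_\epsilon e^{\epsilon x}$ as $x\to-\infty$, for every $\epsilon>0$. It cannot belong to $X^3_\gamma$, so $k$ is not exceptional.

Part $(b)$ holds because $u$ is real, $\mu^\gamma=0$ at $k=0$, and $B1=0$.

To prove $(c)$, let $k\in G$ be large and let $\mu(t)\in X^3_\gamma$ solve \eqref{mueq} at time $t$. Put $f=e^\theta(1+\mu(t))$. By Lemma \ref{lem:decay}, the function $e^{-\theta}(f_t-Bf)$ belongs to $X^3_\gamma$. By the Lax equation it is annihilated by $L_k$, so it vanishes. Thus $f=\Phi^\gamma$, and $(c)$ follows from \eqref{largek}.
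\end{proof}

\subsection{The spectral function $D$}
Let $k$ be close to the positive real axis. Then $k$ has a larger real part than $\omega^{\pm1}k$. Since $u_0\in L^1$, Levinson's theorem \cite[Chapter 3]{CL} shows that, for every solution of $f'''+u_0f'=k^3f$, the limit
\[
\ell_k(f)=\lim_{x\to+\infty}k^{-j}e^{-kx}f^{(j)}(x)
\]
exists and is the same for $j=0,1,2$, and that the linear functional $\ell_k$ is not zero. The convergence is locally uniform in $k$, so $\ell_k(f)$ is holomorphic whenever $f$ is. In this notation, $\psi(\cdot,k)=\Phi^\gamma(\cdot,0,k)$ and $D(k)=\ell_k(\psi)$.

\begin{proposition}[Properties of $D$]\label{prop:D}
The function $D$ is real-analytic on $(0,\infty)$ and $D(+\infty)=1$. For small $k>0$, the sign of $D(k)$ is $(-1)^{\ind u_0}$.
\end{proposition}
\begin{proof}
The derivative of $e^{-kx}(\psi''+k\psi'+k^2\psi)$ is $-e^{-kx}u_0\psi'$. Hence
\begin{equation}\label{Dformula}
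3k^2D(k)=3k^2-\int u_0\,(\partial+k)(1+\mu^\gamma)\,dx,
\end{equation}
and $D(+\infty)=1$ by \eqref{largek}.

The function $\mu^\gamma$ is holomorphic near $k=0$, with values in $X^3_\gamma$, and it vanishes at $k=0$. So $h=\psi'/k$ is holomorphic at $k=0$. It satisfies $h''+u_0h=k^2\psi$, and $h-e^{kx}$ decays exponentially as $x\to-\infty$. Therefore $h=\chi+k\chi_1+O(k^2)$, where $\chi$ is given by \eqref{chi} and $\chi_1$ is the solution of the same equation with $\chi_1-x\to0$ at $-\infty$. Now \eqref{Dformula} gives
\[
3D(k)=\frac{\chi'(+\infty)}{k}+3-\int u_0(\chi_1-x\chi)\,dx+O(k).
\]
The sign of $\chi$ near $+\infty$ is $(-1)^{\ind u_0}$. This proves the claim if $\chi'(+\infty)\ne0$.

Otherwise $\chi$ has a limit $\beta\neq0$ at $+\infty$. The relation $\chi\chi_1'-\chi'\chi_1=1$ then gives $\chi_1'(+\infty)=\beta^{-1}$. Thus
\[
-\int u_0\chi_1=\beta^{-1}-1,\qquad\int xu_0\chi=\int\chi'=\beta-1,
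\]
and $3D(0+)=1+\beta+\beta^{-1}$. This number has the sign of $\beta$.
\end{proof}

Equation \eqref{SK} is invariant under $(x,t)\mapsto(-x,-t)$, and reflection preserves the index. Hence Theorem \ref{thm:main} $(ii)$ follows from Theorem \ref{thm:spectral}, Proposition \ref{prop:D} and Lemma \ref{lem:cons}.

\section{The function $M$}

It remains to prove Theorem \ref{thm:spectral}. In this section and the next we assume that $D<0$ on an interval $[k_1,k_2]$, where $0<k_1<k_2$, and that $T_+=\infty$. We will reach a contradiction.

Let $a=\min(k_1/8,\eta/6)$. We cover $\C$ by four open sectors $\Omega_j$, and assign a weight $\gamma_j$ to each:
\begin{align*}
\Omega_1&=\{\alpha_+<4a,\ \alpha_-<4a\},&\gamma_1&=5a,\\
\Omega_2&=\{\alpha_+<2a,\ \alpha_->3a\},&\gamma_2&=5a/2,\\
\Omega_3&=\{\alpha_+>3a,\ \alpha_-<2a\},&\gamma_3&=5a/2,\\
\Omega_4&=\{\alpha_+>a,\ \alpha_->a\},&\gamma_4&=a/2.
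\end{align*}
Then $\overline\Omega_j\subset G_{\gamma_j,a/2}$. Let $Z$ be the smallest set that is invariant under multiplication by $\omega$ and contains $0$, $1$ and, for each $j$, the points of $\overline\Omega_j$ that are exceptional for $\gamma_j$. The set $Z$ is finite and invariant under complex conjugation.

The sectors overlap in strips of fixed width. We can therefore choose a smooth partition of unity $\{\zeta_j\}$ subordinate to $\{\Omega_j\}$, with bounded gradients, such that near each point of $Z$ one of the $\zeta_j$ equals $1$. Define
\[
\Phi(x,t,k)=\sum_{j=1}^4\zeta_j(k)\Phi^{\gamma_j}(x,t,k),\qquad M=e^{-\theta}\Phi,\qquad k\in\C\setminus Z.
\]
The function $\Phi$ solves \eqref{lax}. It is smooth in $k$ outside $Z$, meromorphic near $Z$, and holomorphic near $[0,\infty)$, where it equals $\Phi^{\gamma_1}$.

For $k\notin Z$ we have $\Phi(x,0,k)=e^{kx}(1+o(1))$ as $x\to-\infty$. By looking at the terms with the smallest $\re q$, we obtain the following fact:
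\begin{equation}\label{indep}
\begin{gathered}
\text{the solutions }\Phi(\cdot,0,q),\ q^3=k^3,\text{ are linearly independent, and if}\\
\sum_qc_q\Phi(x,0,q)=O(e^{\beta x})\text{ as }x\to-\infty,\text{ then }c_q=0\text{ whenever }\re q<\beta.
\end{gathered}
\end{equation}

\begin{lemma}[The $\bar\partial$-equation]\label{lem:dbar}
There are bounded functions $r_\pm(k)$, independent of $(x,t)$, such that
\begin{equation}\label{dbar}
\bar\partial M(x,t,k)=\sum_\pm r_\pm(k)\,e^{z_\pm x-z_\pm^5t}\,M(x,t,\omega^{\pm1}k),\qquad k\notin Z.
\end{equation}
The function $r_\pm$ vanishes near $Z$ and outside the strip $a/2\le\alpha_\pm\le7a$.
\end{lemma}
\begin{proof}
At $t=0$, the function $\bar\partial\Phi=e^{kx}\sum_j(\bar\partial\zeta_j)\mu^{\gamma_j}$ solves $Lf=k^3f$, and it is $O(e^{(\re k+a/2)x})$ as $x\to-\infty$. By \eqref{indep},
\begin{equation}\label{dbarPhi}
\bar\partial\Phi(k)=r_+(k)\Phi(\omega k)+r_-(k)\Phi(\omega^{-1}k),
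\end{equation}
with $r_\pm=0$ where $\alpha_\pm<a/2$. By Cramer's rule the functions $r_\pm$ are continuous. They vanish where all the $\zeta_j$ are locally constant. The relation \eqref{dbarPhi} extends to all $t$, and \eqref{phase} turns it into \eqref{dbar}.

We show that $r_-(k)=0$ if $\alpha_-(k)>7a$; the proof for $r_+$ is symmetric. We may assume that $k$ lies in two of the sectors. Then $k\in\Omega_2\cap\Omega_4$ and $a<\alpha_+(k)<2a$. The point $q=\omega k$ satisfies
\[
\alpha_-(q)=-\alpha_+(k)<0,\qquad\alpha_+(q)=\alpha_-(k)-\alpha_+(k)>5a,
\]
so it lies in $\Omega_3$ only. At $t=0$, consider
\[
h=e^{-qx}\big(\bar\partial\Phi(k)-r_+(k)\Phi(q)\big)=r_-(k)e^{-qx}\Phi(\omega^{-1}k).
\]
For $x>0$, the first expression shows that $h=O(e^{3ax/2})-r_+(k)\mu^{\gamma_3}(x,q)$. For $x<0$, the second shows that $h=O(e^{5ax})$. These bounds may be differentiated in $x$. Thus $h\in X^3_{\gamma_3}$ and $L_qh=0$. Since $q\notin Z$, we get $h=0$, and so $r_-(k)=0$.

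Finally, the two strips have bounded intersection. So for large $k$ at most one term in \eqref{dbar} is present. At $(x,t)=(0,0)$ the left-hand side is bounded for large $k$, and $M\to1$, by Proposition \ref{prop:basic} $(c)$. Hence $r_\pm$ is bounded.
\end{proof}

We turn to the poles. Let $Z'=Z\setminus[0,\infty)$.

\begin{lemma}[Behavior near $Z'$]\label{lem:poles}
For each $p\in Z'$ there are functions $c^p_\pm(k)$, meromorphic near $p$ and independent of $(x,t)$, such that
\begin{equation}\label{regular}
\Phi(x,t,k)+\sum_\pm c^p_\pm(k)\Phi(x,t,\omega^{\pm1}k)
\end{equation}
is holomorphic at $k=p$. They have the following properties:
\begin{enumerate}[$(a)$]
\item $c^p_\pm=0$ unless $\re(\omega^{\pm1}p)>\re p$.
\item Let $\kappa\in Z\cap[k_1,\infty)$, and let $m(\kappa)\ge0$ be the order of vanishing of $D$ at $\kappa$. Then $c_-^{\omega\kappa}$ and $c_+^{\omega^{-1}\kappa}$ have poles of order at most $m(\kappa)$ at $\omega\kappa$ and $\omega^{-1}\kappa$, respectively. If $m(\kappa)>0$, then at least one of these orders equals $m(\kappa)$.
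\end{enumerate}
\end{lemma}
\begin{proof}
Near $p$ we have $\Phi=\Phi^\gamma$ for a single weight $\gamma$. Replace $u_0$ by a smooth cutoff that agrees with it far to the left and has small supremum norm. Then the Neumann series in the proof of Proposition \ref{prop:basic} converges for all $k$ near $p$. Continue the resulting solution to the right with the original equation. This gives a solution $f^p(x,k)$ of $Lf=k^3f$ at $t=0$ that is holomorphic near $p$ and satisfies
\[
e^{-kx}f^p=1+O(e^{\gamma x}),\qquad x\to-\infty.
\]
Applying \eqref{indep} to $f^p-\Phi$, we find that $f^p$ has the form \eqref{regular} at $t=0$ and that $(a)$ holds. The coefficients are meromorphic by Cramer's rule. For general $t$, the function \eqref{regular} is the extension of $f^p$, so it is holomorphic at $p$.

Now let $\kappa$ be as in $(b)$. At the points $\omega^{\pm1}\kappa$, the two numbers $\alpha_\pm$ are $0$ and $3\kappa/2>4a$, in some order. Hence $\gamma=5a/2$ at these points. For $k$ near $\kappa$ and $t=0$, write the two relations as
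\begin{equation}\label{realpole}
f_\pm(x,k)=\Phi(x,0,\omega^{\pm1}k)+d_\pm(k)\psi(x,k).
\end{equation}
The first term on the right is $o(e^{kx})$ as $x\to+\infty$, so $d_\pm=\ell_k(f_\pm)/D(k)$. The solutions $\psi,f_+,f_-$ are linearly independent at $k=\kappa$, by their behavior at $-\infty$. If $\ell_\kappa(\psi)=D(\kappa)=0$, then $\ell_\kappa(f_+)$ and $\ell_\kappa(f_-)$ cannot both vanish, because $\ell_\kappa\ne0$. This proves $(b)$.
\end{proof}

Let $\nu\ge1$ be an upper bound for the orders of all poles of $\Phi$, and set
\[
Q(k)=\prod_{p\in Z'}(k-p)^\nu,\qquad n=\deg Q\ge2,\qquad F(x,t,k)=Q(k)M(x,t,k).
\]
The polynomial $Q$ is real and positive on $[0,\infty)$. The function $F(x,t,\cdot)$ is smooth on $\C$ and holomorphic in a fixed neighborhood of $Z$. By \eqref{realpole}, we also have $\nu\ge m(\kappa)$ for $\kappa\in Z\cap[k_1,\infty)$. For a polynomial $P$, let $\|P\|$ be the largest modulus of its coefficients.

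\begin{proposition}[Polynomial approximation]\label{prop:poly}
For all sufficiently large $t$ and all $x\le-8k_1^4t$, there is a monic polynomial $P_{x,t}$ of degree $n$ such that
\begin{equation}\label{approx}
\sup_{k\in\C}|F(x,t,k)-P_{x,t}(k)|\le Ce^{-ct}\|P_{x,t}\|,
\end{equation}
where $C$ and $c$ are independent of $(x,t)$. If $P_{x,t}(k)=k^n-\frac13U(x,t)k^{n-1}+\cdots$, then $U(\cdot,t)$ is a real primitive of $u(\cdot,t)$.
\end{proposition}
\begin{proof}
Let
\[
N=N(x,t)=\sup_k(1+|k|)^{-n}|F(x,t,k)|.
\]
By Proposition \ref{prop:basic}, $N$ is finite and locally bounded in $x$. Write $z_\pm=\alpha+i\xi$. On the support of $r_\pm$ we have $a/2\le\alpha\le7k_1/8$, and so
\[
\re z_\pm^5=\alpha(5\xi^4-10\alpha^2\xi^2+\alpha^4)\ge\alpha(\xi^4-6\alpha^4)\ge\alpha(\xi^4-4k_1^4).
\]
Consequently
\[
\re(z_\pm x-z_\pm^5t)\le-\tfrac12at\,(4k_1^4+\xi^4).
\]
On the same set, $Q(k)/Q(\omega^{\pm1}k)$ is bounded and $|k|\le C(1+|\xi|)$. For $t\ge1$, Lemma \ref{lem:dbar} therefore gives
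\[
|\bar\partial F(x,t,k)|\le CNe^{-ct}e^{-|k|},\qquad k\in\C.
\]
The solid Cauchy transform $E$ of $\bar\partial F$ then satisfies $|E|\le CNe^{-ct}$, and $F-E$ is entire. Since $F\sim k^n$ at infinity, $P_{x,t}=F-E$ is a monic polynomial of degree $n$, with $\|P_{x,t}\|\le CN$. Also $N\le C\|P_{x,t}\|+CNe^{-ct}$. So $N\le C\|P_{x,t}\|$ for large $t$, which proves \eqref{approx}.

Let $\mu=M-1$ and let $k\to+\infty$ along the real axis. By \eqref{approx}, the real functions $k\mu$ converge locally uniformly in $x$ to $-U/3$ plus a real constant. On the other hand, \eqref{mueq} gives
\[
3(k\mu)_x+u=-3\mu_{xx}-u\mu-k^{-1}(\mu_{xxx}+u\mu_x),
\]
and the right-hand side tends to zero in the sense of distributions. Hence $U_x=u$.
\end{proof}

We next express Lemma \ref{lem:poles} as $n$ linear conditions on $F$. For $p\in Z'$, $0\le l<\nu$ and $H$ holomorphic near $Z$, define
\[
\Lambda_{p,l}(H)=\Res_{k=p}\ (k-p)^l\bigg[\frac HQ(k)+\sum_\pm c_\pm^p(k)\frac HQ(\omega^{\pm1}k)\bigg].
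\]
These functionals depend only on the derivatives of $H$ on $Z$ up to some order $d$. Let
\[
\mathcal E=\bigoplus_{q\in Z}\mathcal E_q,\qquad\mathcal E_q=\{g(y)e^{qy}:\ g\text{ is a polynomial with }\deg g\le d\},
\]
and let $\pi_q$ be the projection onto $\mathcal E_q$. We identify a functional $\Lambda$ on $d$-jets at $Z$ with the function $w(y)=\Lambda(e^{ky})\in\mathcal E$, and write $\Lambda(H)=\langle w,H\rangle$. Then
\[
\langle w,P\rangle=(P(\partial_y)w)(0),\qquad\langle w,e^\theta H\rangle=\langle S_{x,t}w,H\rangle,
\]
where $P$ is any polynomial and $S_{x,t}=\exp(x\partial_y+9t\partial_y^5)$ acts on $\mathcal E$.

Let $W\subset\mathcal E$ be the span of the $\Lambda_{p,l}$. For fixed $p$, the components $\pi_p\Lambda_{p,l}$, $0\le l<\nu$, are linearly independent. By Lemma \ref{lem:poles} $(a)$, the other components of $\Lambda_{p,l}$ belong to points with larger real part. Hence $\dim W=n$. Put $V_{x,t}=S_{x,t}W$.

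By Lemma \ref{lem:poles}, $\langle w,F(x,t,\cdot)\rangle=0$ for all $w\in V_{x,t}$. Cauchy's estimates near $Z$ and \eqref{approx} now give
\begin{equation}\label{annih}
|(P_{x,t}(\partial_y)w)(0)|\le Ce^{-ct}\|P_{x,t}\|\,\|w\|,\qquad w\in V_{x,t},
\end{equation}
for any fixed norm on $\mathcal E$.

\section{Proof of Theorem \ref{thm:spectral}}

Fix a compact interval $J\subset[k_1,k_2]\setminus Z$ of positive length, and let $I=\{9k^4:k\in J\}$. We call a sequence $(x_j,t_j)$ \emph{admissible} if
\begin{enumerate}[$-$]
\item $t_j\to+\infty$ and $\operatorname{dist}(-x_j/t_j,I)\to0$;
\item there are $R_j\to\infty$ such that $\mathfrak q_{u(t_j)}\ge0$ on $C_c^\infty((x_j-R_j,x_j+R_j))$.
\end{enumerate}
Admissible sequences exist. Indeed, divide $-tI$ into $\ind u_0+1$ intervals of equal length. By Lemma \ref{lem:cons}, $\mathfrak q_{u(t)}$ is nonnegative on the test functions supported in one of them.

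Let $\mathcal K$ be the set of all limits of $V_{x_j,t_j}$ along admissible sequences, taken in the compact Grassmannian of $n$-dimensional subspaces of $\mathcal E$. The set $\mathcal K$ is nonempty, it is closed by a diagonal argument, and it is invariant under translations in $y$.

For $V\in\mathcal K$, let $\Delta_V$ be the Wronskian of a basis of $V$. It is an entire function, and it is not identically zero. Where $\Delta_V(y)\ne0$, let $P_V(y,\partial_y)$ be the monic differential operator of order $n$ that annihilates $V$. Then
\[
P_V(y,k)=k^n-\tfrac13U_V(y)k^{n-1}+\cdots,\qquad U_V=3\Delta_V'/\Delta_V.
\]

\begin{lemma}\label{lem:limit}
Suppose that $V_{x_j,t_j}\to V$ along an admissible sequence. Then $\Delta_V$ has no real zeros, $U_V$ is real, and $\ind U_V'=0$. Moreover, locally uniformly in $y\in\R$ and $k\in\C$,
\begin{equation}\label{conv}
F(x_j+y,t_j,k)\to P_V(y,k),\qquad U(x_j+y,t_j)\to U_V(y).
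\end{equation}
\end{lemma}
\begin{proof}
Choose bases of $V_{x_j,t_j}$ that converge to a basis of $V$. Their translates by $y$ are bases of $V_{x_j+y,t_j}$. Applied to these, \eqref{annih} is a linear system for the $n$ lower coefficients of $P_{x_j+y,t_j}$, with an error $o(1)\|P_{x_j+y,t_j}\|$. Its matrix converges to the Wronskian matrix of $V$ at $y$. On compact sets where $\Delta_V\ne0$, the error can therefore be absorbed, and $P_{x_j+y,t_j}\to P_V(y,\cdot)$ uniformly. Together with \eqref{approx}, this proves \eqref{conv} away from the zeros of $\Delta_V$. In particular $U_V$ is real.

Let $f$ be a compactly supported Lipschitz function that is constant near each real zero of $\Delta_V$. Integrate by parts in the inequality $\mathfrak q_{u(t_j)}(f(\cdot-x_j))\ge0$ and let $j\to\infty$. We obtain
\begin{equation}\label{form}
\int\big(f'^2+2U_Vff'\big)\,dy\ge0.
\end{equation}
Suppose that $\Delta_V$ has a real zero $y_0$ of order $l\ge1$. Then $U_V=3l/(y-y_0)+O(1)$ near $y_0$. Take $f=1$ for $|y-y_0|\le\epsilon$, $f=0$ for $|y-y_0|\ge2\epsilon$, and $f$ linear in between. The left-hand side of \eqref{form} equals
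\[
\frac2\epsilon\big(1-6l(2\log2-1)\big)+O(1),
\]
which is negative for small $\epsilon$. So $\Delta_V$ has no real zeros, and \eqref{form} says that $\ind U_V'=0$.
\end{proof}

\begin{lemma}\label{lem:even}
There are a space $V\in\mathcal K$ and a real monic polynomial $P$ of degree $n$ such that $V=\ker P(\partial_y)$. The number of positive roots of $P$, counted with multiplicity, is even.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:limit}, $U_V(0)$ and $U_V'(0)$ are continuous functions of $V$ on the compact set $\mathcal K$. Since $\mathcal K$ is translation invariant, $U_V$ and $U_V'$ are bounded on $\R$ for each $V\in\mathcal K$. By Lemma \ref{lem:riccati}, $U_V$ has a limit at $+\infty$. Passing to a limit of translates, we obtain $V\in\mathcal K$ for which $U_V$ is constant.

Let $(x_j,t_j)$ be an admissible sequence for this $V$. Fix $k>0$ and put
\[
f_j(y)=e^{ky}F(x_j+y,t_j,k),\qquad U_j(y)=U(x_j+y,t_j)-U_V.
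\]
Then $f_j'''+U_j'f_j'=k^3f_j$. Equivalently, $Y=(f_j,f_j',f_j''+U_jf_j')$ solves
\[
Y_1'=Y_2,\qquad Y_2'=Y_3-U_jY_2,\qquad Y_3'=k^3Y_1-U_j^2Y_2+U_jY_3.
\]
Since $U_j\to0$ locally uniformly, the fundamental matrices of these systems converge to that of the equation $f'''=k^3f$. The limit $e^{ky}P_V(y,k)$ of $f_j$ therefore solves this equation. That is,
\[
3k^2\partial_yP_V+3k\partial_y^2P_V+\partial_y^3P_V=0\qquad\text{for all }k>0.
\]
Comparing the highest powers of $k$, we get $\partial_yP_V=0$. Thus $P=P_V$ has constant coefficients and $V=\ker P(\partial_y)$.

By \eqref{conv} and Proposition \ref{prop:basic} $(b)$, the polynomial $P$ is real and $P(0)=Q(0)>0$. Since $P$ is monic, it has an even number of positive roots.
\end{proof}

\begin{lemma}\label{lem:odd}
Let $V\in\mathcal K$ and $\kappa\in Z\cap(0,\infty)$. Then $\dim(V\cap\mathcal E_\kappa)$ equals $m(\kappa)$ if $\kappa$ lies to the right of $J$, and it equals $0$ if $\kappa$ lies to the left of $J$.
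\end{lemma}
\begin{proof}
Let $V=\lim S_jW$, where $S_j=S_{x_j,t_j}$ along an admissible sequence. The operator $S_j$ preserves each $\mathcal E_q$. Since $|x_j|\le Ct_j$,
\[
\big\|S_j^{\pm1}|_{\mathcal E_q}\big\|\le Ct_j^d\,\big|e^{\pm\theta(x_j,t_j,q)}\big|.
\]
Furthermore,
\begin{equation}\label{gap}
\re\big(\theta(x_j,t_j,\kappa)-\theta(x_j,t_j,\omega^{\pm1}\kappa)\big)=\tfrac32\kappa\,(x_j+9\kappa^4t_j).
\end{equation}
For large $j$, this is at least $ct_j$ if $\kappa$ lies to the right of $J$, and at most $-ct_j$ if $\kappa$ lies to the left of $J$.

Let $\mathcal E'=\mathcal E_{\omega\kappa}\oplus\mathcal E_{\omega^{-1}\kappa}$, and let $W_\kappa\subset\mathcal E_\kappa\oplus\mathcal E'$ be the span of the $\Lambda_{p,l}$ with $p=\omega^{\pm1}\kappa$. The other generators of $W$ have no component in $\mathcal E_\kappa\oplus\mathcal E'$.

Suppose that $\kappa$ lies to the left of $J$. The projection of $W_\kappa$ to $\mathcal E'$ is injective, so $W_\kappa$ is the graph of a linear map $T$ from a subspace of $\mathcal E'$ to $\mathcal E_\kappa$. Then $S_jW_\kappa$ is the graph of $S_jTS_j^{-1}$, whose norm tends to zero by \eqref{gap}. Hence $\pi_\kappa V=0$.

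Suppose that $\kappa$ lies to the right of $J$. Since $Q(\kappa)\neq0$ and $\nu\ge m(\kappa)$, Lemma \ref{lem:poles} $(b)$ shows that
\[
\pi_\kappa W=\pi_\kappa W_\kappa=\mathcal P,\qquad\text{where}\quad\mathcal P=\{g(y)e^{\kappa y}:\deg g<m(\kappa)\}.
\]
The space $\mathcal P$ is invariant under $S_j$, so $\pi_\kappa V\subset\mathcal P$. Choose a linear map $T:\mathcal P\to\mathcal E'$ whose graph lies in $W_\kappa$. For $w\in\mathcal P$, the function $w+S_jTS_j^{-1}w$ belongs to $S_jW$, and it tends to $w$ by \eqref{gap}. Hence $\mathcal P\subset V$, and so $V\cap\mathcal E_\kappa=\mathcal P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectral}]
Let $V$ and $P$ be as in Lemma \ref{lem:even}. Since $\ker P(\partial_y)=V\subset\mathcal E$, every root $\kappa$ of $P$ belongs to $Z$ and has multiplicity $\dim(V\cap\mathcal E_\kappa)$.

Every zero $\kappa\ge k_1$ of $D$ also belongs to $Z$. Indeed, otherwise the three solutions $\Phi(\cdot,0,q)$ with $q^3=\kappa^3$ would form a basis by \eqref{indep}, and $\ell_\kappa$ would vanish on all of them.

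By Lemma \ref{lem:odd}, the number of positive roots of $P$ therefore equals the number of zeros of $D$ to the right of $J$, both counted with multiplicity. This number is odd, because $D<0$ on $J$ and $D(+\infty)=1$. This contradicts Lemma \ref{lem:even}. Hence $T_+<\infty$.
\end{proof}

\appendix

\section{Proof of Corollary \ref{cor}}\label{app}

$(a)$ If $f(0)=0$, then $f(x)^2\le|x|\,\|f'\|_{L^2}^2$, and so $\mathfrak q_{u_0}(f)\ge0$. Thus $\ind u_0\le1$, and the first assertion follows from Theorem \ref{thm:main}. By \eqref{mass}, a nonzero datum of index zero has negative integral. This gives the second assertion.

$(b)$ The P\"oschl--Teller potential $A\sech^2x$ has exactly $m$ bound states when $m(m-1)<A\le m(m+1)$. Take $m=1$ and $m=3$.

$(c)$ It is enough to approximate a real $\phi\in C_c^\infty(\R)$ of even index by functions in $C_c^\infty(\R)$ of odd index. Choose $0\le b\in C_c^\infty((1,2))$ so large that $\mathfrak q_b$ is negative definite on a subspace of $C_c^\infty((1,2))$ of dimension greater than $\ind\phi$. Let $b_\lambda(x)=\lambda^2b(\lambda x)$. As $\lambda\to0$, we have $\|b_\lambda\|_{H^s}\to0$, and the interval $(1/\lambda,2/\lambda)$ eventually misses the support of $\phi$. Fix a small $\lambda$. The function
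\[
i(\sigma)=\ind(\phi+\sigma b_\lambda),\qquad0\le\sigma\le1,
\]
is nondecreasing, and $i(1)>i(0)$ by scaling.

The number $i(\sigma)$ counts the zeros of the corresponding solution $\chi_\sigma$ of \eqref{chi}. Let $\sigma_0=\sup\{\sigma:i(\sigma)=i(0)\}$, and choose $R$ to the right of both supports and of all zeros of $\chi_{\sigma_0}$. These zeros are simple. So for $\sigma$ near $\sigma_0$, the function $\chi_\sigma$ has exactly $i(\sigma_0)$ zeros in $(-\infty,R]$. It has at most one more zero, because it is affine on $[R,\infty)$. It follows that $i(\sigma_0)=i(0)$, that $\sigma_0<1$, and that $i(\sigma)=i(0)+1$ for $\sigma$ slightly larger than $\sigma_0$. Theorem \ref{thm:main} $(ii)$ applies to $\phi+\sigma b_\lambda$ for such $\sigma$. \qed

\end{document}
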